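# Aldous's n^{3/2} conjecture for random flips of triangulations is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous conjectured that the flip walk on triangulations of a convex $n$-gon has relaxation time of order $n^{3/2}$. We prove that it is at least of order $n^{25/16}$. We also obtain an exponent larger than $3/2$ for the branch-rotation chain on cladograms, and improve the lower bound for the chord swap chain on non-crossing matchings.

## 1. Introduction

The relaxation time $t_{\rm rel}$ of a reversible Markov chain is the inverse of its spectral gap. We consider three chains, each with uniform stationary distribution.

**The triangulation walk.** In a triangulation of a convex $n$-gon, erase a uniformly chosen diagonal and draw the other diagonal of the resulting quadrilateral. Aldous [1, 2] conjectured that $t_{\rm rel}=\Theta(n^{3/2})$.

Molloy, Reed and Steiger [13] proved that the mixing time is $\Omega(n^{3/2})$ and at most polynomial. The upper bound was improved to $O(n^5\log n)$ by McShine and Tetali [12] and to $O(n^3\log^3n)$ by Eppstein and Frishberg [7]. In 2026, Alev, Frishberg, Sarantis and Tetali [3] bounded both the mixing and relaxation times by $n^2(\log n)^{O(1)}$. They record $\Omega(n^{3/2})$ as the best known lower bound.

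**The branch-rotation chain.** A cladogram is a tree with $n$ labelled leaves and all other vertices of degree 3. Choose an internal edge uniformly, and regroup the four branches around it in one of the two other ways, chosen uniformly. This move is also called a nearest neighbour interchange.

Aldous [2] poses the problem for this chain together with the triangulation walk. His cladograms are rooted, which amounts to adding one leaf. Spade, Herbei and Kubatko [15] proved $t_{\rm rel}=O(n^4)$, and I know of no lower bound exceeding order $n^{3/2}$. This chain differs from the leaf-reinsertion chain analysed in [8].

**The chord swap chain.** The states are the non-crossing perfect matchings of $2n$ points on a circle. The chain moves to each matching that differs from the current one in exactly two chords with probability $1/(4\binom n2)$. Equivalently, it splits or merges blocks of a non-crossing partition of $[n]$. The bounds recorded by Gross and Šarković [9] are $t_{\rm rel}=O(n^4)$, due to Cohen [5], and $t_{\rm rel}=\Omega(n^{5/2})$, due to Caraceni.

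**Theorem 1.** *There is $c>0$ such that, for all large $n$:*

* *(a) the triangulation walk has $t_{\rm rel}\ge c\,n^{3/2+1/16}$;*
* *(b) the branch-rotation chain has $t_{\rm rel}\ge c\,n^{3/2+1/60}$;*
* *(c) the chord swap chain has $t_{\rm rel}\ge c\,n^{5/2+1/60}$.*

Thus Aldous's conjecture fails even if polylogarithmic corrections are allowed. The same bounds hold for the mixing times, since $t_{\rm mix}\ge(t_{\rm rel}-1)\log2$ [11, Theorem 12.5]. We do not determine the exact exponents.

No bottleneck argument can prove (a), because the flip graph has edge expansion $\Omega(1/(\sqrt n\log n))$ [7].

**Method.** Kortchemski and Marzouk [10] encode a non-crossing structure by a tree so that the sizes of its parts become vertex degrees, and size constraints become degree constraints. We apply a similar encoding, through classical planar duality, to the states, moves and short cycles of the chain simultaneously. These become trees with almost all internal degrees equal to 3. Part (c) uses the bijection of [10] itself.

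Deleting a leaf, the inverse of Rémy's growth step [14], acts on all these trees. It therefore sends electrical flows at size $n+1$ to flows at size $n$. Cauchy–Schwarz then gives exactly the exponent $3/2$. We show that the optimal flow loses a definite amount in this inequality at every size, and that these losses multiply to a power of $n$. To bound the loss we use a discrete Bochner inequality. Such inequalities are normally used to prove that a spectral gap is large [4]. Here one helps prove that it is small.

The proofs of (a) and (b) are self-contained.

## 2. Trees and flows

A *tree* is a finite unrooted tree with no vertex of degree 2 and with leaves labelled $1,\dots,n$. We treat two models together. In the *plane model*, the edges at each vertex have a cyclic order. In the *non-plane model*, they do not.

Let $\Omega_n$ be the set of trees whose internal vertices all have degree 3. Let $\mathcal Q_n$ and $\mathcal P_n$ be the sets of trees with exactly one exceptional internal vertex, of degree 4 and 5 respectively. We call that vertex the *centre*. For $q\in\mathcal Q_n$, let $\ell(q)$ be the number of leaves adjacent to the centre.

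In the dual tree of a dissection, a face with $k$ sides is a vertex of degree $k$. Hence, in the plane model, $\Omega_n$ consists of one copy of the set of triangulations for each cyclic order of the labels. In the non-plane model, it is the set of cladograms.

A *resolution* of a tree $t$ is a tree $T\in\Omega_n$ from which $t$ is obtained by contracting internal edges. Write $\operatorname{Res}(t)$ for the set of resolutions. Each $q\in\mathcal Q_n$ has $r$ resolutions, where $r=2$ in the plane model and $r=3$ in the non-plane model. The walks in (a) and (b) choose one of the $n-3$ internal edges $e$ of $T$ and move to another resolution of $T/e$.

A *flow* $\omega$ assigns to each $q\in\mathcal Q_n$ a function $\omega_q$ on $\operatorname{Res}(q)$ with sum zero. Put
$$|\omega_q|^2=\sum_{T\in\operatorname{Res}(q)}\omega_q(T)^2,\qquad \|\omega\|^2=\sum_q|\omega_q|^2 .$$
Norms and inner products use counting measure, while $\mathbb E$ denotes the uniform average. For $g:\Omega_n\to\mathbb R$, define
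$$(\nabla g)_q(T)=g(T)-\frac1r\sum_{T'\in\operatorname{Res}(q)}g(T'),\qquad \operatorname{div}\omega(T)=\sum_{e\text{ internal}}\omega_{T/e}(T).$$
These operators are adjoint. Set $\Delta=\operatorname{div}\nabla$. The transition matrix of the walk is $I-\frac{r}{(r-1)(n-3)}\Delta$. If $\lambda_n$ is the least positive eigenvalue of $\Delta$, then
$$t_{\rm rel}\ge\frac{n-3}{2\lambda_n}.\tag{1}$$

**Insertion and deletion.** To form $t-x$, delete the leaf $x$, suppress any resulting vertex of degree 2, and relabel preserving order.

Conversely, an *insertion* in a tree with $n$ leaves subdivides an edge and attaches a new leaf there. We choose its label in $[n+1]$, shifting the other labels as needed. In the plane model we also choose a side of the edge. The number of insertions per edge is therefore
$$s=2(n+1)\quad\text{(plane)},\qquad s=n+1\quad\text{(non-plane)}.$$

The $s(2n-3)$ insertions in $T\in\Omega_n$ correspond bijectively to the pairs $(T',x)$ with $T'\in\Omega_{n+1}$ and $T'-x=T$.

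The $s(2n-4)$ insertions in $q\in\mathcal Q_n$ correspond bijectively to the pairs $(q',x)$ with $q'\in\mathcal Q_{n+1}$ and $q'-x=q$. In such a pair, $x$ is not adjacent to the centre. Deleting $x$ then gives a bijection $\operatorname{Res}(q')\to\operatorname{Res}(q)$, and we use it to identify functions on these two sets.

## 3. A test function

Let $W(T)$ be the sum of the distances between all unordered pairs of leaves. On $\Omega_n$, put
$$\mu_n=\mathbb EW,\qquad h_n=W/\mu_n-1 .$$

**Lemma 2.** *The average of $h_{n+1}$ over the insertions in $T\in\Omega_n$ equals $h_n(T)$. Moreover, $\sup_n\mathbb Eh_n^2<\infty$, and $h_n\ne0$ for $n\ge6$.*

*Proof.* If the edge $e$ separates $a_e$ leaves from the rest, then $W=\sum_ea_e(n-a_e)$. Insert a leaf on an edge $f$, and let $\xi$ be the increase in $W$. We sum $\xi$ over the $2n-3$ choices of $f$.

Pairs of old leaves contribute $\sum_fa_f(n-a_f)=W$. For an old leaf $y$, let $b_e(y)$ be the number of leaves separated from $y$ by $e$. The path from $y$ to the new leaf uses all or part of $e$ for exactly $2b_e(y)-1$ choices of $f$. It also always uses the new pendant edge. Pairs containing the new leaf therefore contribute $\sum_y\sum_e2b_e(y)=4W$.

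Thus $\mathbb E[\xi\mid T]=5W(T)/(2n-3)$. A uniform insertion in a uniform tree gives a uniform tree, so
$$\mu_{n+1}=\Big(1+\frac5{2n-3}\Big)\mu_n .$$
This proves the first assertion and shows that $\mu_n\asymp n^{5/2}$.

Since $0\le\xi\le2n^2$, orthogonality of martingale increments gives
$$0\le\mathbb Eh_{n+1}^2-\mathbb Eh_n^2\le\frac{\mathbb E\xi^2}{\mu_{n+1}^2}\le\frac{2n^2\,\mathbb E\xi}{\mu_{n+1}^2}=O(n^{-3/2}),$$
which is summable. Finally, $W$ takes both values 54 and 55 on $\Omega_6$. ∎

The function $h_n$ does not depend on the labels, so it has mean zero on each communicating class. Let $g_n$ be the solution of $\Delta g_n=h_n$ with mean zero on each class. Define
$$R_n=\mathbb E[g_nh_n]=\frac{\|\nabla g_n\|^2}{|\Omega_n|}.$$
We have $0<R_n\le\mathbb Eh_n^2/\lambda_n$ for $n\ge6$. By (1) and Lemma 2,
$$t_{\rm rel}\ge c\,nR_n.\tag{2}$$

If a flow $\eta$ has divergence $h_n$, then $\langle\eta,\nabla g_n\rangle=\|\nabla g_n\|^2$. Cauchy–Schwarz gives Thomson's principle:
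$$\operatorname{div}\eta=h_n\quad\Longrightarrow\quad\|\eta\|^2\ge|\Omega_n|R_n.\tag{3}$$

By (2), parts (a) and (b) of Theorem 1 follow from the next result.

**Theorem 3.** *For $n\ge 6$ we have $R_n\ge c\,n^{1/2+\delta}$, where*
$$\delta=\frac{13}{11}-\frac{\sqrt5}2>\frac1{16}\quad\text{(plane)},\qquad \delta=\frac2{115}>\frac1{60}\quad\text{(non-plane)}.$$

## 4. Deleting a leaf from the optimal flow

Fix $n\ge6$, and write $g=g_{n+1}$ and $\omega=\nabla g$. Define a flow $z$ at size $n$ by averaging over insertions:
$$z_q=\frac1{s(2n-4)}\sum_{(q',x):\,q'-x=q}\omega_{q'} .$$
Put
$$V=\sum_{q\in\mathcal Q_n}\ \sum_{(q',x):\,q'-x=q}|\omega_{q'}-z_q|^2,$$
and define the *loss* $\gamma_n\ge0$ by
$$\gamma_n\|\omega\|^2=V+\sum_{q'\in\mathcal Q_{n+1}}\ell(q')|\omega_{q'}|^2.\tag{4}$$
Each $q'$ occurs in $V$ with $n+1-\ell(q')$ choices of $x$. Expanding the squares gives
$$s(2n-4)\|z\|^2=(n+1-\gamma_n)\|\omega\|^2.\tag{5}$$

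**Lemma 4.** *We have*
$$R_n\le\Big(1-\frac1{2n-3}\Big)\Big(1-\frac{\gamma_n}{n+1}\Big)R_{n+1}.$$

*Proof.* Fix $T\in\Omega_n$. Sum $\omega_{q'}(T')$ over all triples $(q',T',x)$ with $T'\in\operatorname{Res}(q')$ and $T'-x=T$. Grouping by $(T',x)$ and using Lemma 2, we get $s(2n-3)h_n(T)$.

Now group by $(q',x)$. If $x$ is adjacent to the centre of $q'$, then all resolutions of $q'$ give the same tree when $x$ is deleted. Such a pair contributes zero, since $\omega_{q'}$ has sum zero. The other pairs contribute $s(2n-4)\operatorname{div}z(T)$.

Hence $\frac{2n-4}{2n-3}z$ has divergence $h_n$. Apply (3) and (5), together with $(n+1)|\Omega_{n+1}|=s(2n-3)|\Omega_n|$. ∎

Using only $\gamma_n\ge0$, Lemma 4 gives $R_n\ge c\sqrt n$. Consequently
$$\varepsilon_n:=\frac{\|\operatorname{div}\omega\|^2}{\|\omega\|^2}=\frac{\mathbb Eh_{n+1}^2}{R_{n+1}}=O(n^{-1/2}).\tag{6}$$
So $\omega$ is a gradient with very small divergence. We show next that this keeps $\gamma_n$ away from zero.

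## 5. A lower bound on the loss

Let $p\in\mathcal P_{n+1}$. Index the five branches at its centre by $\mathbb Z_5$, in cyclic order in the plane model. Let $L\subseteq\mathbb Z_5$ be the set of branches that are single leaves.

A *pair* is a two-element subset $v\subset\mathbb Z_5$, required to be consecutive in the plane model. Define $p_v\in\mathcal Q_{n+1}$ by moving the two branches in $v$ to a new vertex joined to the centre. Write $\omega_v=\omega_{p_v}$. The following facts are immediate.

* We have $\ell(p_v)=|L\setminus v|$.
* Each $q'\in\mathcal Q_{n+1}$ equals $p_v$ for exactly $4-\ell(q')$ choices of $(p,v)$, one for each internal edge at its centre.
* The resolutions of $p$ correspond to the sets $\{v,v'\}$ of two disjoint pairs. Those containing $v$ are the resolutions of $p_v$.

Define
$$X_p=-2\sum_{T=\{v,v'\}\in\operatorname{Res}(p)}\omega_v(T)\,\omega_{v'}(T).$$

**Lemma 5 (Bochner inequality).** $\ \sum_pX_p\ge(1-\varepsilon_n)\|\omega\|^2$.

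*Proof.* Expand
$$\|\operatorname{div}\omega\|^2=\|\omega\|^2+2\sum_T\sum_{\{e,f\}}\omega_{T/e}(T)\,\omega_{T/f}(T),$$
where $e,f$ are distinct internal edges. Group the terms by the tree $t$ obtained by contracting both edges. The terms where $e$ and $f$ share a vertex contribute $-\sum_pX_p$.

Otherwise $t$ has two vertices of degree 4, and $\operatorname{Res}(t)$ is a product of two sets of size $r$. Let $\Pi_i$ subtract the average over coordinate $i$. The operators $\Pi_1,\Pi_2$ are commuting orthogonal projections. The contribution of $t$ is therefore
$$2\langle\Pi_1g,\Pi_2g\rangle=2\|\Pi_1\Pi_2g\|^2\ge0,$$
with the inner product taken on $\operatorname{Res}(t)$. ∎

For $i\in L$, let $x_i$ be the corresponding leaf and put $z_i=z_{p-x_i}$. If $i\in v$, then $p_v-x_i=p-x_i$. We may thus define
$$V_p=\sum_{i\in L}\sum_{v\ni i}|\omega_v-z_i|^2,\qquad Z_p=\sum_{i\in L}|z_i|^2 .$$

The map $(p,i,v)\mapsto(p_v,x_i)$ is injective. Indeed, we recover $p$ by contracting the edge between the centre and the neighbour of $x_i$. Hence
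$$\sum_pV_p\le V.\tag{7}$$

Every $(p,i)$ arises uniquely by attaching a labelled leaf to the centre of some $q\in\mathcal Q_n$. For each $q$ there are $4(n+1)$ ways to do this in the plane model, and $n+1$ ways in the non-plane model. By (5),
$$\sum_pZ_p=\theta\,\frac{n+1-\gamma_n}{n-2}\,\|\omega\|^2,\tag{8}$$
where $\theta$ and the other constants we need are as follows.

| model | $\theta$ | $\alpha$ | $\beta$ | $\Lambda$ |
|---|---|---|---|---|
| plane | $1$ | $4/11$ | $\sqrt5-1$ | $2$ |
| non-plane | $1/2$ | $14/15$ | $4/3$ | $23/3$ |

In both models, $\delta=(1+\alpha\theta-\beta)/\Lambda$.

**Lemma 6 (local inequality).** *There are real weights $w(p,v)$ such that, for every $q'\in\mathcal Q_{n+1}$,*
$$\sum_{(p,v):\,p_v=q'}w(p,v)\le\beta+\Lambda\ell(q'),\tag{9}$$
*and, for every $p\in\mathcal P_{n+1}$,*
$$X_p+\alpha Z_p\le\sum_vw(p,v)|\omega_v|^2+\Lambda V_p.\tag{10}$$

We prove this in Section 6. Inequality (10) holds for arbitrary $g$ on $\operatorname{Res}(p)$ and arbitrary zero-sum functions $z_i$.

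*Proof of Theorem 3.* Suppose first that $\gamma_n\le3$. Then (8) is at least $\theta\|\omega\|^2$. Sum (10) over $p$ and use Lemma 5, (9), (7) and (4). After division by $\|\omega\|^2$, this gives
$$1-\varepsilon_n+\alpha\theta\le\beta+\Lambda\gamma_n .$$
So $\gamma_n\ge\delta-\varepsilon_n/\Lambda$. This also holds trivially if $\gamma_n>3$. By Lemma 4 and (6),
$$\log\frac{R_{n+1}}{R_n}\ge\frac1{2n-3}+\frac{\gamma_n}{n+1}\ge\frac{1/2+\delta}{n}-O(n^{-3/2}).$$
Summing over $n$ proves the theorem. ∎

## 6. Proof of the local inequality

### 6.1 The plane model

The pairs are $v_j=\{j,j+1\}$ for $j\in\mathbb Z_5$. Put $\kappa=(\sqrt5-1)/4$, so that $4\kappa^2+2\kappa=1$ and $0.309<\kappa<0.31$. All decimals below are exact. Define
$$w_j=w(p,v_j)=\begin{cases}\kappa&\text{if }L\setminus v_j=\varnothing,\\ 1.8&\text{if }L\setminus v_j=\{j+2\}\text{ or }\{j+4\},\\ -0.4&\text{if }L\setminus v_j=\{j+3\},\\ 2.5&\text{if }|L\setminus v_j|\ge2.\end{cases}$$

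At the centre of $p_{v_j}$, branch $j+3$ is opposite the new edge. For $\ell(q')=0,1,2,3$, the sum in (9) is therefore
$$4\kappa,\qquad 1.8+1.8-0.4,\qquad 5,\qquad 2.5,$$
respectively. Each is at most $4\kappa+2\ell(q')$, which proves (9).

The resolutions of $p$ are $T_j=\{v_j,v_{j+2}\}$. Those of $p_{v_j}$ are $T_j$ and $T_{j-2}$. Set $y_j=(g(T_j)-g(T_{j-2}))/\sqrt2$. Then
$$\sum_jy_j=0,\qquad|\omega_{v_j}|^2=y_j^2,\qquad X_p=\sum_jy_jy_{j+2}.$$

For $i\in L$, we have $T_i-x_i=T_{i+2}-x_i$. Also $\omega_{v_i}(T_i)=y_i/\sqrt2$ and $\omega_{v_{i-1}}(T_{i+2})=-y_{i-1}/\sqrt2$. With $\zeta=\sqrt2\,z_i(T_i-x_i)$, the contribution of $i$ to $\Lambda V_p-\alpha Z_p$ is
$$2(y_i-\zeta)^2+2(y_{i-1}+\zeta)^2-\tfrac4{11}\zeta^2 .$$
Its minimum over $\zeta$ is $\varphi(y_{i-1},y_i)$, where
$$\varphi(a,b)=(a+b)^2-\tfrac1{10}(a-b)^2 .$$
It remains to show that, whenever $\sum_jy_j=0$,
$$F_L(y):=\sum_jw_jy_j^2-\sum_jy_jy_{j+2}+\sum_{i\in L}\varphi(y_{i-1},y_i)\ge0 .$$

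If $|L|\ge4$, every weight is $2.5$. Since $\varphi(a,b)\ge-0.2(a^2+b^2)$, we get $F_L\ge(2.5-1-0.4)\sum_jy_j^2\ge0$.

Up to rotation, there are six other sets $L$, listed in the table below. Each is invariant under $i\mapsto-i$, so $F_L$ is invariant under $y_j\mapsto y_{4-j}$. It therefore suffices to check the odd and even vectors separately:
$$y=(a,b,0,-b,-a)\qquad\text{and}\qquad y=(a,b,-2a-2b,b,a).$$

Write $[A,B,C]$ for $Aa^2+2Bab+Cb^2$. The first two sums in $F_L$ give
$$[2w_0,\ 1,\ 2w_1+1]\quad\text{(odd)},$$
$$[2w_0+4w_2+4,\ 4w_2+1,\ 2w_1+4w_2-1]\quad\text{(even)}.$$
The leaves add the following terms.

* Leaf $0$ adds $[-0.4,0,0]$ in the odd case and $[4,0,0]$ in the even case.
* Leaves $1$ and $4$ together add $[1.8,2.2,1.8]$ in both cases.
* Leaves $2$ and $3$ together add $[0,0,1.8]$ in the odd case and $[7.2,2.8,0.2]$ in the even case.

The resulting forms are:

| $L$ | $w_0,w_1,w_2$ | odd | even |
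|---|---|---|---|
| $\varnothing$ | $\kappa,\kappa,\kappa$ | $[2\kappa,\,1,\,2\kappa+1]$ | $[6\kappa+4,\,4\kappa+1,\,6\kappa-1]$ |
| $\{0\}$ | $\kappa,\,1.8,\,-0.4$ | $[2\kappa-0.4,\,1,\,4.6]$ | $[2\kappa+6.4,\,-0.6,\,1]$ |
| $\{1,4\}$ | $1.8,\,-0.4,\,2.5$ | $[5.4,\,3.2,\,2]$ | $[19.4,\,13.2,\,10]$ |
| $\{2,3\}$ | $2.5,\,1.8,\,\kappa$ | $[5,\,1,\,6.4]$ | $[4\kappa+16.2,\,4\kappa+3.8,\,4\kappa+2.8]$ |
| $\{0,1,4\}$ | $1.8,\,2.5,\,2.5$ | $[5,\,3.2,\,7.8]$ | $[23.4,\,13.2,\,15.8]$ |
| $\{0,2,3\}$ | $2.5,\,2.5,\,-0.4$ | $[4.6,\,1,\,7.8]$ | $[18.6,\,2.2,\,2.6]$ |

Every entry satisfies $A>0$ and $AC\ge B^2$. In the first row $AC=B^2$, by $4\kappa^2+2\kappa=1$. The closest other case is
$$4.6\,(2\kappa-0.4)>4.6\cdot0.218=1.0028>1.$$
This proves (10) in the plane model.

### 6.2 The non-plane model

Set $w(p,v)=1/3$ if $L\subseteq v$, and $w(p,v)=3$ otherwise. The sum in (9) equals $\beta$ when $\ell(q')=0$. Otherwise it is at most $9=\beta+\Lambda$. This proves (9).

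The ten pairs are the vertices of the Petersen graph, and the fifteen resolutions of $p$ are its edges. Let $M$ be its vertex–edge incidence matrix, and put $H=2I-\frac13M^{\mathsf T}M$. For $T=\{v,v'\}$ we have $Hg(T)=\omega_v(T)+\omega_{v'}(T)$. Hence, on $\operatorname{Res}(p)$,
$$\sum_v|\omega_v|^2=\langle g,Hg\rangle,\qquad X_p=\langle g,Hg\rangle-\|Hg\|^2 .$$
The Petersen graph has adjacency eigenvalues $3,1,-2$, so $MM^{\mathsf T}$ has eigenvalues $6,4,1$. The eigenvalues of $H$ are thus $0,\frac23,\frac53,2$, and
$$X_p\le\tfrac13\sum_v|\omega_v|^2.\tag{11}$$
This proves (10) when $L=\varnothing$.

In the other cases we use the following inequality, valid for vectors $u,z$ and $A,B>0$:
$$A|u|^2+B|u-z|^2\ge\frac{AB}{A+B}|z|^2.\tag{12}$$

**Case $|L|\ge2$.** For each $i\in L$, choose $i'\in L\setminus\{i\}$. Three pairs $v$ contain $i$ but not $i'$. For each of them, (12) gives
$$\tfrac13|\omega_v|^2+\Lambda|\omega_v-z_i|^2\ge\tfrac{23}{72}|z_i|^2\ge\tfrac\alpha3|z_i|^2 .$$
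Sum these inequalities. Each pair is used at most twice, so
$$\alpha Z_p\le\Lambda V_p+\tfrac23\sum_{v:\,L\not\subseteq v}|\omega_v|^2 .$$
Adding (11) proves (10).

**Case $|L|=1$.** We may assume $L=\{0\}$. Let $F(g,z_0)$ be the right side of (10) minus the left side. It is a quadratic form in $(g,z_0)$.

The Klein four-group permutes the indices $1,2,3,4$ and fixes each of the three resolutions $\rho=ij|kl$ of $p-x_0$. Its action on $g$ therefore preserves $F$. Let $\bar g$ be the average of $g$ under this action. Then
$$F(g,z_0)=F(\bar g,z_0)+F(g-\bar g,0).$$
The last term is nonnegative by (11), so we may assume that $g$ is invariant.

Each resolution of $p$ arises by attaching $x_0$ to one of the five edges of a four-branch tree $\rho$. By invariance, $g$ has a common value $a_\rho$ on the four outer positions. Write $a_\rho+t_\rho$ for its value on the middle position, and put $u_\rho=a_\rho-\frac13\sum_\sigma a_\sigma$.

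For $v=\{0,i\}$ we have $\omega_v(\rho)=u_\rho$. For $\rho=ij|kl$, each of $\omega_{\{i,j\}}$ and $\omega_{\{k,l\}}$ takes the value $2t_\rho/3$ on the middle position and $-t_\rho/3$ on its two outer positions. Therefore
$$X_p=\sum_\rho\Big(\tfrac83u_\rho t_\rho-\tfrac89t_\rho^2\Big),$$
and
$$F=\sum_\rho\Big(\tfrac43u_\rho^2-\tfrac83u_\rho t_\rho+\tfrac{44}9t_\rho^2+\tfrac{92}3\big(u_\rho-z_0(\rho)\big)^2-\tfrac{14}{15}z_0(\rho)^2\Big).$$
Minimising over $t_\rho$ shows that the first three terms sum to at least $\frac{32}{33}u_\rho^2$. By (12),
$$F\ge\Big(\tfrac{736}{783}-\tfrac{14}{15}\Big)|z_0|^2\ge0 .$$

This completes the proof of Lemma 6, and hence of Theorem 3 and Theorem 1(a),(b). ∎

## 7. Non-crossing partitions: proof of Theorem 1(c)

Let $NC_n$ be the set of non-crossing partitions of $[n]$. View $\pi\in NC_n$ as the permutation that cycles each block in increasing order, and match $2i$ with $2\pi(i)-1$. This is the standard bijection with non-crossing matchings. A chord swap corresponds to splitting one block in two, or to the reverse move. Write $\pi\sim\pi'$ in this case. For every nonzero $f$ with mean zero,
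$$\frac1{t_{\rm rel}}\le\frac C{n^2}\cdot\frac{\sum_{\pi\sim\pi'}(f(\pi)-f(\pi'))^2}{\sum_\pi f(\pi)^2}.\tag{13}$$

### The test function

The bijection of [10], which goes back to [6], sends $\pi$ to the rooted plane tree with vertices $0,\dots,n$ in lexicographic order whose sets of siblings are the blocks of $\pi$. Its first-child/next-sibling encoding is a rooted binary plane tree $B(\pi)$, with internal vertices $1,\dots,n$ in preorder. Explicitly:

* the right child of $b$ is the next element of its block, or a leaf if there is none;
* the left child of $b$ is $b+1$ if $b+1$ is the least element of a block, and is a leaf otherwise.

Attach an extra leaf to the root. Every cladogram with $n+2$ leaves has $2^n$ plane embeddings. Hence, for uniform $\pi$, the tree $B(\pi)$ has the unlabelled shape of a uniform cladogram.

Let $g,h,R$ denote $g_{n+2},h_{n+2},R_{n+2}$ in the non-plane model. The function $g$ does not depend on the labels, so we can set $f(\pi)=g(B(\pi))$. Then $\mathbb Ef=0$, and Cauchy–Schwarz gives
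$$\mathbb Ef^2\ge R^2/\mathbb Eh^2\ge cR^2.\tag{14}$$
Put
$$D=\sum_\pi\sum_e|(\nabla g)_{B(\pi)/e}|^2=3|NC_n|R .$$

We also need the crude bound
$$\|f\|_\infty\le n^{O(1)}.\tag{15}$$
A function of the unlabelled shape has the same variance and Dirichlet form for the walks in (a) and (b). Indeed, in a uniform embedding, the flip at a given edge realises each of the two interchanges with probability $1/2$. The polynomial bound on the relaxation time in (a) [3] therefore gives $\|e^{-t\Delta}h\|\le e^{-t/n^{C}}\|h\|$.

Here $\|h\|\le e^{O(n\log n)}$. We also have $\|e^{-t\Delta}h\|_\infty\le\|h\|_\infty\le n^3$. Integrating the smaller of these two bounds in $g=\int_0^\infty e^{-t\Delta}h\,dt$ proves (15).

### Cuts

The *descent* from an internal vertex $a$ of $B(\pi)$ is the following path $a=c_0,c_1,\dots,c_d$. Its first step goes to the left child. Each later step goes to the right child if that child is internal, and to the left child otherwise. It stops at a leaf. Call $d$ the *depth* of $(\pi,a)$.

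Suppose $a$ has a successor $b$ in its block. Then $c_{d-1}=b-1$, and $c_d$ is its left child. The *cut* $(\pi,a)$ splits the block into its elements $\le a$ and its elements $\ge b$. Call the resulting partition $\pi^a$. By the description of $B$, the cut exchanges the right subtree of $a$ with the leaf $c_d$.

We claim that, for every $k\ge1$,
$$\sum_{\text{cuts of depth}\le k}(f(\pi)-f(\pi^a))^2\le16k^3D.\tag{16}$$

For $0\le j<d$, let slot $j$ be the child position of $c_j$ that is off the descent. Let slot $d$ be the position of $c_d$. Perform the cut by exchanging the subtrees in slots
$$(0,1),(1,2),\dots,(d-1,d),\quad\text{and then}\quad(d-2,d-1),\dots,(0,1).$$
There are fewer than $2k$ steps. The step $(d-1,d)$ exchanges siblings and does not change $g$. Every other step $(j,j+1)$ is an interchange at the edge $e=c_jc_{j+1}$ of the current tree $B$. The square of the change in $g$ is then at most $2|(\nabla g)_{B/e}|^2$.

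A given $(B,e)$ is used at most $4k^2$ times. To see this, specify $j$, $d$, which of the two phases is in progress, and which child position of $c_{j+1}$ continues the path. The earlier vertices of the path are the ancestors of $c_j$. Slots $j+2,\dots,d-1$ hold their original subtrees, so the rest of the path follows the descent rule, with its last step to the left. This determines the path, and undoing the exchanges recovers $(\pi,a)$. Cauchy–Schwarz now gives (16).

### General splits

Call $\pi$ *good* if all its blocks have size at most $k$ and all its descents have depth at most $k$.

For uniform $\pi$, the tree $B(\pi)$ is a critical binary Galton–Watson tree conditioned on an event of probability $\Theta(n^{-3/2})$. In the unconditioned tree, each step of a descent or of a chain of right children reaches a leaf with conditional probability at least $1/4$. A union bound over the first $n$ internal vertices shows that the proportion of partitions that are not good is $O(n^{5/2}(3/4)^k)$.

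Each partition has at most $n^2$ neighbours. By (15), we can choose $k=O(\log n)$ so that the pairs $\pi\sim\pi'$ that are not both good contribute at most $|NC_n|$ to the numerator of (13).

Now let $\pi,\pi'$ be good, with $\pi'$ obtained by splitting a block $\{b_1<\dots<b_m\}$ of $\pi$. Since $\pi'$ is non-crossing, the part not containing $b_1$ is a run $\{b_i,\dots,b_j\}$ with $i\ge2$. If $j=m$, the split is a single cut. Otherwise, $\pi$ and $\pi'$ are joined by the three cuts
$$(\pi,b_j),\qquad(\pi^{b_j},b_{i-1}),\qquad(\pi',b_{i-1}),$$
the last two of which have the same result. All three have depth at most $k$, because the first cut does not alter the left subtree of $b_{i-1}$.

Any one of these cuts, together with its position in the list, determines the split up to $k$ choices:

* for the first, $b_i$ lies in the block of $b_j$;
* for the second, $b_j$ is the maximum of the block of $b_{i-1}$, and $b_{j+1}$ is reached within $k$ steps of the descent from $b_j$;
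* for the third, $b_j$ lies on the descent from $b_{i-1}$, since it equals or is an ancestor of $b_{j+1}-1$.

By (16), the good pairs contribute $O(k^4D)$ to the numerator of (13). Combining this with (14) and Theorem 3, we obtain
$$\frac1{t_{\rm rel}}\le\frac C{n^2}\cdot\frac{k^4R+1}{R^2}=O\big(n^{-5/2-2/115}\log^4n\big).$$
Since $2/115>1/60$, this proves Theorem 1(c). ∎
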